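\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LP}{\mathrm{LP}}
\DeclareMathOperator{\scol}{scol}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tw}{tw}

\begin{document}
\title{Weighted Problems on Polynomial-Expansion Graphs:\\ Approximation Schemes and Matching Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Har-Peled and Quanrud gave PTAS's for the cardinality versions of \textsf{Independent Set} and \textsf{Dominating Set} on graphs of polynomial expansion. We determine what happens when the vertices have weights. For expansion of order $k$ and fixed $\eps$, we $(1+\eps)$-approximate weighted dominating set in time $\exp(\log^{O(k)}n)$. For low-density graphs the time is polynomial, which gives PTAS's for weighted geometric set cover and hitting set.

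The general bound is tight. Under ETH, for all large $k$ and an absolute constant $\eps$, approximating weighted independent set, vertex cover or dominating set within $1\pm\eps$ takes time $\exp(\log^{\Omega(k)}n)$. Thus these problems have no PTAS. We also refute, unconditionally, Dvo\v{r}\'ak's conjecture that classes with strongly sublinear separators are fractionally treewidth-fragile.
\end{abstract}

\section{Introduction}

\paragraph{Motivation.}
Suppose we must cover a set of points by shapes, and every shape has a price. If the prices are equal and the shapes have low density, local search gets within $1+\eps$ of the optimum. This follows from the main theorem of Har-Peled and Quanrud \cite{HQ}, a PTAS for dominating set in every class of polynomial expansion. Their analysis counts vertices, and it does not apply when prices differ. In planar graphs weights make little difference, and one might expect the same here. We show that this expectation is correct for the geometric instances and wrong in general.

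\paragraph{Plan of attack.}
We first reduce weighted domination to the task of lowering the treewidth by deleting a light set of vertices. We then build very sparse graphs in which this task is impossible, and encode hard formulas in them.

\begin{figure}[t]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
Problem and class & Approximation scheme & Hardness (ETH)\\ \hline
Unweighted, order $k$ & PTAS \cite{HQ}, linear time \cite{DLP} & \\ \hline
Weighted independent set, order $k$ & QPTAS \cite{Dv18,DL} & $\exp(\log^{\Omega(k)}n)$: Thm.~\ref{thm:hard}\\ \hline
Weighted dominating set, order $k$ & $\exp(\log^{O(k)}n)$: Cor.~\ref{cor:qptas} & $\exp(\log^{\Omega(k)}n)$: Thm.~\ref{thm:hard}\\ \hline
Weighted dominating set, low density & PTAS: Cor.~\ref{cor:geom} & \\ \hline
\end{tabular}
\caption{The complexity of $(1\pm\eps)$-approximation for a small fixed $\eps$.}
\end{figure}

\subsection{Background}

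\subsubsection{Optimization problems}
An instance of \emph{weighted dominating subset} consists of a graph $G=(V,E)$, sets $R,D\subseteq V$, costs $c:D\to\mathbb{Q}_{\ge0}$, and a \emph{reach} $r_u\le r$ for each $u\in R$, where $r$ is a constant. We seek a cheapest subset of $D$ that has a vertex within distance $r_u$ of every $u\in R$. We assume that $D$ itself is feasible. Dominating set is the case $R=D=V$ and $r_u=1$. Vertex cover is the case in which $R$ consists of new vertices subdividing the edges.

\subsubsection{Graph classes}

\paragraph{Polynomial expansion.}
An \emph{$r$-shallow minor} of $G$ is obtained from a subgraph by contracting disjoint subgraphs of radius at most $r$. Let $\nabla_r(G)$ be the largest ratio of edges to vertices in such a minor. A class has \emph{bounded expansion} if $\nabla_r$ is bounded on it for each $r$, and expansion of \emph{order $k$} if $\nabla_r=O((r+1)^k)$. For subgraph-closed classes, polynomial expansion is equivalent to having strongly sublinear separators \cite{DN}.

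\paragraph{Density.}
A family of objects in $\mathbb{R}^d$ has \emph{density} $\rho$ if every set meets at most $\rho$ objects whose diameter is at least its own. For constant $\rho$ and $d$, the intersection graphs have polynomial expansion \cite{HQ}.

\paragraph{Fragility.}
A class is \emph{fractionally treewidth-fragile} if for every $\eta>0$ there is a $t$ such that each graph $G$ in the class has a random vertex set $X$ with $\tw(G-X)\le t$ and $\Pr[v\in X]\le\eta$ for all $v$. It is \emph{efficiently} so if the distribution can be listed in polynomial time. Dvo\v{r}\'ak \cite{Dv16} conjectured that all hereditary classes with strongly sublinear separators are fractionally treewidth-fragile. The conjecture is still listed as open in \cite{Mun}.

\subsubsection{Further related work}
The local search of \cite{HQ} was generalized and implemented in linear time in \cite{DLP}, again without weights. Weighted maximization problems have a PTAS on efficiently fragile classes and a QPTAS under polynomial expansion \cite{Dv18,DL,Dv22}. Bonnet and Chang \cite{BC} recently obtained a QPTAS for weighted independent set and vertex cover under a weaker separator assumption.

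Less is known about weighted minimization. There are PTAS's on the narrower Baker classes \cite{Dv20,MWZ}, and Dvo\v{r}\'ak \cite{Dv22} asked for PTAS's on efficiently fragile classes. For weighted dominating set under polynomial expansion, the best previous guarantee we know of is a constant factor (see \cite{Dv22}).

\subsection{Our results}
\begin{enumerate}
\item[(A)] \textbf{Weighted domination.} For expansion of order $k$, weighted dominating subset can be $(1+\eps)$-approximated in time $\exp(2^{O(1/\eps)}\log^{4k+3}n)$. On efficiently fragile classes it has a PTAS, which answers the question of \cite{Dv22} for this problem. See Corollary~\ref{cor:qptas}.
\item[(B)] \textbf{Weighted geometric set cover and hitting set.} Both have a PTAS for objects of low density, see Corollary~\ref{cor:geom}.
\item[(C)] \textbf{Matching hardness.} Under ETH, weighted independent set, vertex cover and dominating set require time $\exp(\log^{\Omega(k)}n)$, see Theorem~\ref{thm:hard}. So none of the general quasi-polynomial schemes above can be made polynomial.
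\item[(D)] \textbf{Separators do not imply fragility.} The conjecture of \cite{Dv16} fails even for polylogarithmic expansion, see Theorem~\ref{thm:fragile}.
\end{enumerate}

\paragraph{The main technical step.}
Subdividing each edge of a hard instance $K$ times makes it sparser, but divides its gap by $K$. Lemma~\ref{lem:stretch} lengthens connections by a factor of $K$ while losing only an additive $O(1/\log^2K)$ in the gap. It uses many copies of the instance, whose variables serve as subdivision vertices for one another.

\paragraph{Paper organization.}
Section~\ref{sec:prelim} collects the structural tools. The algorithms are in Section~\ref{sec:alg} and the lower bounds are in Section~\ref{sec:hard}. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Orderings}
Fix a linear order $\prec$ on $V$. Let $W_r(v)$ be the set of vertices $z$ joined to $v$ by a path of length at most $r$ whose earliest vertex is $z$. Let $S_r(v)$ be the set of $z\preceq v$ joined to $v$ by a path of length at most $r$ whose interior comes after $v$. Put $\scol_r(G)=\max_v|S_r(v)|$, so that $\scol_0(G)=1$.

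In a class of bounded expansion, for fixed $r$, an order with $|W_r(v)|=O(1)$ for all $v$ can be computed in polynomial time \cite{Dv13}. The following is also standard.

\begin{lemma}\label{lem:scol}
For every order, $\nabla_r(G)\le\scol_{4r+1}(G)$.
\end{lemma}
\begin{proof}
In an $r$-shallow minor, take the contracted set $B$ whose earliest vertex $v$ is latest. For each neighboring set $B'$, there is a path in $B\cup B'$ of length at most $4r+1$ from $v$ to the earliest vertex of $B'$. Its first vertex preceding $v$ lies in $B'\cap S_{4r+1}(v)$. Thus every $r$-shallow minor has a vertex of degree less than $\scol_{4r+1}(G)$.
\end{proof}

\subsection{Breaking a graph}
\begin{defn}
A class is \emph{$t$-breakable}, for a function $t(\eta,n)$, if a polynomial-time algorithm does the following. Given a graph $G$ in the class, weights $w\ge0$ and $\eta>0$, it returns a set $X$ with $w(X)\le\eta\,w(V)$ and a tree decomposition of $G-X$ of width at most $t(\eta,n)$.
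\end{defn}

An efficiently fragile class has bounded expansion \cite{Dv16}. It is also breakable with $t$ independent of $n$, by taking the lightest set in the distribution.

The next lemma is essentially in \cite{Dv18}, and uses the method of Plotkin, Rao and Smith \cite{PRS}. We prove it because we need the exponent.

\begin{lemma}\label{lem:prs}
A class with expansion of order $k$ is $t$-breakable for $t=O((\eta^{-1}\log^2n)^{2k+1})$.
\end{lemma}
\begin{proof}
Scale so that $w(V)=1$, and add $1/n$ to every weight. Let $\gamma=\eta/(2\log_2 2n)$. Pick an even $L=O(\gamma^{-1}\log n)$ with $(1+\gamma)^{L/2}>2n$, and $h=O(L^k)$ such that $K_h$ is not an $L$-shallow minor.

We process each component recursively. A call receives a connected set $U$ and a list of disjoint, pairwise adjacent sets outside $U$. Each listed set has radius at most $L$ and size at most $hL+1$. Together they contain all neighbors of $U$ outside $X$. First drop the listed sets with no neighbor in $U$.

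Suppose that $G[U]$ has diameter at most $L$. Pick $u\in U$, and let $B$ consist of $u$ and shortest paths in $G[U]$ from $u$ to a neighbor of each listed set. Add $B$ to the list. The list is a shallow clique minor, so it has fewer than $h$ members. Make its union a bag, and recurse on the components of $U\setminus B$.

Otherwise $G[U]$ has two disjoint balls of radius $L/2$, and one of them weighs at most $w(U)/2$. By the choice of $L$, some smaller concentric ball $B$ is followed by a layer of weight at most $\gamma w(B)$. Move this layer to $X$, charge it to $B$, and recurse on the remaining components.

A vertex is charged only when the weight of its set halves. Hence $w(X)\le2\gamma\log_2 2n=\eta$. The bags have size $O(h^2L)$, and the recursion arranges them into a tree decomposition.
\end{proof}

\section{Approximation algorithms}\label{sec:alg}

Throughout this section, $G$ belongs to a $t$-breakable class of bounded expansion. Hidden constants depend on the class and on $r$. Fix an order with $|W_{2r}(v)|\le A=O(1)$ for all $v$.

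\subsection{Hubs and ports}
Let $H$ be the graph that joins each $v$ to the other vertices of $W_{2r}(v)$. Every set $W_r(u)$ is a clique of $H$. The next lemma follows an idea of Dvo\v{r}\'ak and Lahiri \cite{DL}.

\begin{lemma}\label{lem:H}
Given $w$ and $\eta$, one can compute a set $X'$ with $w(X')=O(\eta)w(V)$, and a tree decomposition of $H-X'$ with bags of size at most $A(t(\eta,n)+1)$.
\end{lemma}
\begin{proof}
For each $v$, let $P_v$ be the union of one witnessing path for each member of $W_{2r}(v)$. Then $|P_v|=O(1)$. Break $G$ with the weights $y\mapsto\sum_{v:\,y\in P_v}w(v)$, obtaining $X$. The set $X'=\{v:P_v\cap X\ne\emptyset\}$ has the required weight.

Let $W'$ denote $W_{2r}$ computed in $G-X$. Replace each bag $B$ by $\bigcup_{y\in B}W'(y)\setminus X'$. The set $\{y:z\in W'(y)\}$ is connected in $G-X$, so the bags containing $z$ form a subtree. Since $W'(v)=W_{2r}(v)$ for $v\notin X'$, every edge of $H-X'$ lies in a bag.
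\end{proof}

A \emph{port} is a pair $q=(z,j)$ with $z\in V$ and $0\le j\le r$. We call $z$ its \emph{hub}. Define
\begin{align*}
D_q&=\{v\in D: z\in W_r(v),\ \dist(v,z)\le j\},\\
Q_u&=\{(z,\,r_u-\dist(u,z)): z\in W_r(u),\ \dist(u,z)\le r_u\}.
\end{align*}
Consider the earliest vertex of a shortest path from $u$ to $v$. It shows that $v\in D$ is within reach of $u$ if and only if $v\in D_q$ for some $q\in Q_u$. Also, $|Q_u|\le A$, and each $v$ lies in $O(1)$ sets $D_q$. To \emph{open} $q$ is to buy a cheapest vertex of $D_q$. Let $c(q)$ be its cost.

\subsection{The relaxation}
The \emph{state} of a vertex $z$ consists of a bit $x_z$, which is zero unless $z\in D$, and a value $y_q\in D_q\cup\{\bot\}$ for each port $q$ with hub $z$. There are two kinds of constraints:
\begin{enumerate}
\item[(i)] if $y_q=v$, then $x_v=1$;
\item[(ii)] for each $u\in R$, some $q\in Q_u$ has $y_q\ne\bot$.
\end{enumerate}
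Each constraint involves a clique of $H$.

Let $m=\lceil1/\eps\rceil$, $\eta=\eps2^{-m}$ and $\ell=A(t(\eta,n)+1)$. We use the Sherali--Adams relaxation, which was applied to maximization on fragile classes in \cite{MWZ}. For every set of at most $\ell$ vertices, it has a distribution on their states that obeys the constraints within the set. These distributions have consistent marginals.

Write $\bar x_v=\Pr[x_v=1]$, and minimize $\sum_vc(v)\bar x_v$. This linear program has size $n^{O(\ell)}$, and its value $\LP$ is at most the optimum.

\subsection{The result}
\begin{theorem}\label{thm:alg}
On a $t$-breakable class of bounded expansion, weighted dominating subset can be $(1+\eps)$-approximated in time $n^{O(t(\eta,n)+1)}$ times a polynomial in the input length, where $\eta=2^{-O(1/\eps)}$.
\end{theorem}
\begin{proof}
Let $p_q=\Pr[y_q\ne\bot]$. By (i), $\Pr[y_q=v]\le\bar x_v$, so $\sum_qc(q)p_q=O(\LP)$. Consider the thresholds $\tau=2^{-i}/A$ for $i=1,\dots,m$. Those that are at most $p_q$ sum to at most $2p_q$. Hence one of the thresholds satisfies
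\begin{equation}\label{eq:heavy}
\tau\sum_{q:\,p_q\ge\tau}c(q)=O(\eps\,\LP).
\end{equation}
Fix this $\tau$, and call $q$ \emph{heavy} if $p_q\ge\tau$. Let $T_u$ be the set of heavy ports in $Q_u$. By (ii), it is not empty.

Give each vertex $z$ the weight $c(z)\bar x_z$ plus the costs of its heavy ports. The total weight is $O(\LP/\tau)$, so Lemma~\ref{lem:H} gives a set $X'$ of weight $O(\eps\,\LP)$. Sample states for $V\setminus X'$ bag by bag, each time conditioning on the vertices shared with the parent bag. Every bag then has the distribution prescribed by the linear program. Make the following purchases.
\begin{enumerate}
\item Buy every $v\notin X'$ with $x_v=1$.
\item Buy every $v\in X'$ that equals a sampled value $y_q$.
\item Open every heavy port whose hub is in $X'$.
\item For every distinct set $T=T_u$ with no hub in $X'$, if $y_q=\bot$ for all $q\in T$, open the port of $T$ with the latest hub.
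\end{enumerate}
Every $u\in R$ is now served through a port of $T_u$. The expected cost of step 1 is at most $\LP$. That of steps 2 and 3 is at most a constant times the weight of $X'$.

In step 4, the hubs of $T_u$ form a clique, so they lie in a bag. By (ii), if all ports of $T_u$ have value $\bot$, then a port of $Q_u$ that is not heavy has another value. So this event has probability at most $A\tau$. If $z$ is the latest hub of $T$, then all hubs of $T$ lie in $W_{2r}(z)$, and each has one port in $T$. Thus a heavy port is the latest port of at most $(r+2)^A$ distinct sets $T$. By \eqref{eq:heavy}, step 4 has expected cost $O(\eps\,\LP)$.

The amount charged is a sum of terms, each depending on the states in one bag. Dynamic programming therefore finds states that obey (i) and are charged at most the expectation. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:qptas}
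For expansion of order $k$, weighted dominating subset can be $(1+\eps)$-approximated in time $\exp(2^{O(1/\eps)}\log^{4k+3}n)$, times a polynomial in the input length. On every efficiently fractionally treewidth-fragile class it has a PTAS.
\end{corollary}

For weighted independent set, time $\exp(\log^{O(k)}n)$ follows directly from Lemma~\ref{lem:prs}, since the optimum is $\Omega(w(V))$.

\subsection{Geometric applications}
We assume that the intersection graph and the bounding boxes of the objects are given.

\begin{corollary}\label{cor:geom}
For objects of constant density $\rho$ in $\mathbb{R}^d$, with $d$ fixed, weighted dominating set, weighted discrete set cover and weighted discrete hitting set have PTAS's.
\end{corollary}
\begin{proof}
Adding the input points as objects raises the density by at most one, and turns the last two problems into dominating subset. It remains to break the graph, for which we use shifted quadtrees as in \cite{Chan}.

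Take an odd $N\ge d/\eta$ with $N=O(1/\eta)$, and scale so that all $\ell_\infty$-diameters are below $1/N$. The \emph{level} of an object is the largest $j$ for which its $\ell_\infty$-diameter is below $2^{-j}/N$. Single points have level $\infty$.

For $0\le i<N$, shift the grids of side $2^{-j}$ by $(i/N,\dots,i/N)$. Delete each object whose bounding box meets a hyperplane of the grid of its level. Since $N$ is odd, the $N$ offsets are equally spaced modulo $2^{-j}$. So an object is deleted for at most $d$ shifts, and some shift deletes at most an $\eta$ fraction of the weight.

Order the survivors by level. A path from an object $f$ of level $j$ through later survivors stays in the cell of $f$. Hence the members of $S_\infty(f)$ meet this cell and have diameter at least $2^{-j-1}/N$. There are $O(\rho N^d)$ of them, and $O(\rho)$ if $f$ is a point. The sets $S_\infty(f)$ are the bags of a tree decomposition, so Theorem~\ref{thm:alg} applies with $t=O(\rho/\eta^d)$.
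\end{proof}

\section{Hardness of approximation}\label{sec:hard}

\subsection{Tools from complexity theory}
The exponential time hypothesis (ETH) implies that 3SAT on $N$ variables has no $2^{o(N)}$-time algorithm \cite{IP}. We use two further results.

\paragraph{The PCP theorem \cite{ALMSS}.}
A 3CNF formula can be converted in polynomial time into another one, preserving satisfiability. If the original is unsatisfiable, every assignment violates a constant fraction of the new clauses.

\paragraph{Proofs of proximity \cite{BGHSV,DR,Din}.}
From a Boolean circuit one can compute, in polynomial time, a list of tests. Each test reads a constant number $q_0$ of bits from the circuit's input and from a proof string. Every accepted input has a proof that passes all tests. An input at relative distance $\gamma$ from all accepted inputs fails an $\Omega(\gamma)$ fraction of the tests, whatever the proof.

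\subsection{Games}
Our instances are interactive oracle proofs \cite{BCS}, written out as trees.

\begin{defn}
A \emph{game} $\Gamma$ is a finite rooted tree with a probability distribution on the children of each inner node. It has a set of \emph{variables}, each \emph{born} at some node. A \emph{play} is a random path from the root to a leaf. Each leaf $\lambda$ has
\begin{itemize}
\item an \emph{output} $O_\lambda$, which is a set of variables born on the path to $\lambda$;
\item a probability distribution $w_\lambda$ on $O_\lambda$;
\item a nondeterministic circuit that accepts at least one labeling of $O_\lambda$.
\end{itemize}
The \emph{distance} of a labeling of the variables at $\lambda$ is the least $w_\lambda$-weight of labels that must be changed for the circuit to accept. The \emph{gap} of $\Gamma$ is the minimum, over labelings, of the expected distance. The game is \emph{satisfiable} if some labeling is accepted at all leaves.

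The \emph{width} of $\Gamma$ is the maximum of the output sizes, label lengths and circuit sizes. Its size $|\Gamma|\ge2$ counts nodes and variables.
\end{defn}

The \emph{graph} of a game joins two variables if they share an output. We order the variables by a preorder traversal of the tree, and $\scol_r(\Gamma)$ refers to this graph and this order.

To play one game and \emph{then} another means to hang a separate copy of the second below every leaf of the first. An occurrence of a game inside a larger one is a \emph{block}. A \emph{link} of a block is a path in the graph of the whole game whose ends are born in the block and whose interior is born below the block's leaves. Adjacent variables are born at comparable nodes, which gives the following.

\begin{observation}\label{obs:local}
(a) Suppose that the ends of a path are born before some random choice and its interior is born after it. Then all its edges come from outputs below a single outcome of that choice.

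(b) If $y\in S_r(x)$, then $y$ is born on the path from the root to the node of $x$. The interior of a witnessing path is born in the subtree of that node.
\end{observation}

\begin{defn}
Let $\Lambda\ge2$. A game $\Gamma'$ is \emph{$\Lambda$-built} from $\Gamma$ if both have width at most $\Lambda$ and the following hold.
\begin{itemize}
\item Each play visits at most $\Lambda$ blocks of $\Gamma$. It visits at most $\Lambda$ other nodes, each with at most $\Lambda$ children and $\Lambda$ variables.
\item In a block of $\Gamma$, each variable is replaced by at most $\Lambda$ \emph{clones}, ordered consistently with $\Gamma$.
\item A clone is in an output of $\Gamma'$ only if its original is in the output of its block on that play.
\end{itemize}
It has \emph{stretch} $K$ if every link of a $\Gamma$-block between clones of distinct variables has length at least $K$. Stretch $1$ is automatic.
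\end{defn}

\begin{lemma}\label{lem:built}
If $\Gamma'$ is $\Lambda$-built from $\Gamma$ with stretch $K$, then $\log|\Gamma'|\le\Lambda^{O(1)}\log|\Gamma|$ and $\scol_r(\Gamma')\le\Lambda^{O(1)}\scol_{\lfloor r/K\rfloor}(\Gamma)$.
\end{lemma}
\begin{proof}
There are at most $(\Lambda|\Gamma|)^\Lambda$ plays, which gives the first bound.

Let $y\in S_r(x)$, and suppose that $x$ and $y$ are not in a common $\Gamma$-block. By Observation~\ref{obs:local}(b), $y$ is either a clone of an output variable of an earlier block on the path to $x$, or a variable at one of the other nodes of that path. This leaves $\Lambda^{O(1)}$ possibilities.

If they are in a common $\Gamma$-block, cut the witnessing path at the variables of this block. The pieces are links. By Observation~\ref{obs:local}(a), the originals of the ends of a piece are equal or adjacent in $\Gamma$. If they are distinct, the piece has length at least $K$. So the original of $y$ lies in $S_{\lfloor r/K\rfloor}$ of the original of $x$.
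\end{proof}

\subsection{Stretching a game}
In this subsection and the next, $p$ is a sufficiently large integer and $\delta=p^{-2}$.

\begin{lemma}\label{lem:stretch}
From a game $\Gamma$ of width at most $2^p$, one can construct a game $\Gamma'$ that is $2^{O(p)}$-built from $\Gamma$ with stretch $2^p$. If $\Gamma$ is satisfiable then so is $\Gamma'$, and $\gap\Gamma'\ge\min(\gap\Gamma,10^{-3})-10\delta$.
\end{lemma}

The basic step plays a \emph{main} game, then a \emph{helper} game, and only then discards most of the main output. The helper records what the main output should be, so it ties together parts that are never output together. Connections between those parts pass through the helper, which doubles their length. The helper is itself made of copies of $\Gamma$, so its weight is not wasted.

\subsubsection{The construction}
Set
\[
T=8p,\quad J=\lceil16\ln p\rceil\le p,\quad \theta=2000,\quad \xi=1/100,\quad \theta'=\xi^2/2.
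\]
A \emph{location of height $h$} is a bit string $(z_{-T},\dots,z_h)$. The distance between two distinct locations is $2^i$, where $i$ is the largest index at which they differ. Let $\nu$ be the distribution on pairs of bits in which each bit is independently $1$ with probability $3/16$.

We define subgames $\HH(s,h)$. Every variable of $\HH(s,h)$ has a fixed location of height $h$. Every play produces, for each location $z$, a distribution $w_z$ on variables located at $z$. The variables in the supports of these distributions form the output. In the rules below, $z$ ranges over the locations of height $h-1$.

\paragraph{Climbing, for $s<T$.}
Play $\theta/\theta'$ rounds in succession. In a round, play the main game $\HH(s+1,h+1)$, then the helper $\HH(s+1,h-1)$, and then draw $\omega\sim\nu$.

A main variable located at $(z,\omega')$, for any pair of bits $\omega'$, gets the location $(z,0)$. A helper variable located at $z$ gets $(z,1)$. At $(z,0)$ the round outputs the main game's distribution $w_{(z,\omega)}$. At $(z,1)$ it outputs the helper's $w_z$.

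\paragraph{Harvesting, for $T\le s<T+J$ and $h\ge2p-(s-T)$.}
Play $\theta/\delta$ rounds. The main game of a round is $\Gamma$, with a clone $(v,z)$ located at $(z,1)$ for every variable $v$ and every $z$. Next comes the helper $\HH(s+1,h-1)$, whose location $z$ becomes $(z,0)$. Finally, draw $v$ from the output distribution of the main game.

At $(z,1)$ the round outputs the clone $(v,z)$. At $(z,0)$ it outputs the helper's $w_z$.

\medskip
In both cases, the distribution at a location is the average over the rounds. For all other pairs $(s,h)$ the subgame is \emph{trivial}: it is a single node that outputs one new variable at each location.

\paragraph{Labels.}
A label consists of an \emph{own label}, which is a label of $\Gamma$, and a \emph{record}. The record has a field for each $\Gamma$-block completed before the variable was born. The field holds a labeling of that block's output.

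Consider a play of a subgame, or of a single round. A \emph{witness} for it assigns an accepted labeling to the output of each $\Gamma$-block within it. An output variable \emph{agrees} with the witness if
\begin{itemize}
\item the fields of its record that belong to these blocks match the witness, and
\item when it is a clone of $v$, its own label is the label that the witness gives to $v$.
\end{itemize}
Agreement with a witness implies agreement with its restriction to any smaller subgame containing the variable.

Let $\Gamma'=\HH(0,0)$. Its output distribution is $\sum_z\mu_*(z)w_z$, where under $\mu_*$ each bit is independently $1$ with probability $3/16$. Its circuit accepts if all output variables agree with a common witness.

A play visits at most $(2\theta/\theta')^T(2\theta/\delta)^J=2^{O(p)}$ blocks of $\Gamma$, and there are $2^{O(p)}$ locations. So $\Gamma'$ is $2^{O(p)}$-built from $\Gamma$. If $\Gamma$ is satisfiable, use a satisfying labeling in every block and fill in the records truthfully. This satisfies $\Gamma'$.

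\subsubsection{The stretch}
We claim that every link of a block of $\HH(s,h)$ is at least as long as the distance between the locations of its ends. For $s=0$ this holds because all distances are at most $1$.

Assume the claim for a block of $\HH(s,h)$, and take a link of the main or helper block of one of its rounds. Cutting this link at the variables of the enclosing block gives links of the enclosing block. By the triangle inequality, its length is at least the distance between the locations of its ends in the enclosing block. This proves the claim for the helper. It also proves it for a climbing main block when the ends have the same top two bits.

Now consider a link of the main block whose ends have different top two bits or, when harvesting, are clones of distinct variables. The last choice of the round never keeps both ends. By Observation~\ref{obs:local}(a), the link must pass through a variable of this round's helper. In the enclosing block, that variable is at distance $2^h$ from both ends. So the link has length at least $2^{h+1}$.

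This completes the induction, as locations of height $h+1$ are at distance at most $2^{h+1}$. Harvesting happens only at heights $h\ge p$, so $\Gamma'$ has stretch $2^p$.

\subsubsection{The gap}
Let $\beta=\min(\gap\Gamma,10^{-3})$. We may assume that $\beta\ge8\delta$. Define
\[
b(s,h)=\begin{cases}
0&\text{if trivial},\\
(\beta-8\delta)\bigl(1-(7/8)^{T+J-s}\bigr)&\text{if harvesting},\\
\frac34b(s+1,h+1)+\frac14b(s+1,h-1)&\text{if climbing}.
\end{cases}
\]
Then $0\le b\le\beta$, and $b$ is nondecreasing in $h$. A walk of $8p$ steps that goes up with probability $3/4$ ends below $2p$ with probability at most $e^{-p/4}$. Also $(7/8)^J\le\delta$. Hence $b(0,0)\ge\beta-10\delta$.

Call a distribution $\mu$ on locations \emph{admissible} if every bit, conditioned on any values of the higher bits, is $1$ with probability in $[1/8,1/4]$. Given a labeling and a play of $\HH(s,h)$, let $\Delta_\mu$ be the minimum, over witnesses, of the weight under $\sum_z\mu(z)w_z$ of the variables that disagree.

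We prove, by downward induction on $s$, that every labeling and every admissible $\mu$ satisfy
\begin{equation}\label{eq:inv}
\Ex\,e^{-\theta(\Delta_\mu-b(s,h))}\le1.
\end{equation}
For $\Gamma'$ and $\mu_*$, Jensen's inequality then gives $\gap\Gamma'\ge b(0,0)$, which proves the lemma.

For trivial subgames \eqref{eq:inv} is clear. Otherwise write $b=b(s,h)$, and let $Z$ be defined like $\Delta_\mu$, but for a single round. Then $\Delta_\mu$ is at least the average of $Z$ over the rounds. By conditioning on the earlier rounds, it suffices to prove, for one round and an arbitrary labeling, that
\[
\Ex\,e^{-\theta'(Z-b)}\le1\ \text{ when climbing},\qquad \Ex\,e^{-\delta(Z-b)}\le1\ \text{ when harvesting}.
\]

Let $a$ be the $\mu$-probability of the top bit assigned to the main game. Let $\mu_M$ and $\mu_H$ be the distributions of the lower bits, conditioned on the main game's and the helper's top bit. Both are admissible. Let $Y$ be the helper's $\Delta_{\mu_H}$, and let $b_H=b(s+1,h-1)$.

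If some witness of the main game is recorded by more than half of the helper's output weight, call it $g$. Otherwise let $g$ be any witness of the main game. Note that $g$ is determined before the last choice of the round.

Let $e$ be the weight, under $\mu_M$, of the kept main variables that disagree with $g$. A witness of the round either restricts to $g$ or disagrees with at least half of the helper. Therefore
\begin{equation}\label{eq:round}
Z\ge\min\bigl(ae+(1-a)Y,\ (1-a)/2\bigr).
\end{equation}
We use repeatedly that $e^{-x}\le1-x+x^2$ for $|x|\le1$.

\paragraph{Harvesting rounds.}
Here $a\in[1/8,1/4]$, so \eqref{eq:round} gives $Z\ge ae+(1-a)\min(Y,1/8)$.

For each $z$, the own labels of the clones $(\cdot,z)$ form a labeling of $\Gamma$. Since $g$ is accepted, a random $v$ disagrees with $g$ with probability at least the distance of this labeling. Thus $\Ex\,e\ge\beta$. Moreover,
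\[
\min(Y,1/8)-b_H\ge\bigl(1-e^{-\theta(Y-b_H)}\bigr)/\theta,
\]
because the right side is at most $Y-b_H$ and at most $1/\theta$. By induction, $\Ex\min(Y,1/8)\ge b_H$. It follows that $\Ex Z\ge\beta/8+7b_H/8=b+\delta$. Hence $\Ex\,e^{-\delta(Z-b)}\le1-\delta^2+\delta^2=1$.

\paragraph{Climbing rounds.}
Here $a\in[3/4,7/8]$, and $e=e_\omega$ depends on the last choice. Put
\[
U_\omega=ae_\omega+(1-a)Y,\qquad \bar U=\Ex_\omega U_\omega,\qquad V_\omega=(1-\xi)\bar U+\xi U_\omega.
\]
By \eqref{eq:round}, $Z\ge Z_\omega:=\min(U_\omega,1/16)$.

Let $\nu_\omega$ be the mixture of $\nu$, with weight $1-\xi$, and the point mass at $\omega$, with weight $\xi$. Even after conditioning on the top bit, the point mass has share below $1/13$. So the product $\mu_M\times\nu_\omega$ is admissible. Let $\Delta^\omega$ be the main game's $\Delta$ for this product. Evaluating the witness $g$ shows that $V_\omega\ge a\Delta^\omega+(1-a)Y$.

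For each fixed $\omega$, apply the induction hypothesis to the helper, conditioned on the main play, and then to the main game. By Jensen's inequality, it holds with $(1-a)\theta$ and $a\theta$ in place of $\theta$. Since $a\,b(s+1,h+1)+(1-a)b_H\ge b$, we get
\begin{equation}\label{eq:V}
\Ex\,e^{-\theta(V_\omega-b)}\le1.
\end{equation}
It remains to show that, for fixed plays of the main game and the helper,
\begin{equation}\label{eq:point}
\frac1{\theta'}\,\Ex_\omega\bigl[e^{-\theta'(Z_\omega-b)}-1\bigr]\le\frac1\theta\,\Ex_\omega\bigl[e^{-\theta(V_\omega-b)}-1\bigr].
\end{equation}
Indeed, taking expectations in \eqref{eq:point} and using \eqref{eq:V} gives the required bound.

The left side of \eqref{eq:point} is at most $-(\Ex_\omega Z_\omega-b)+\theta'\,\Ex_\omega(Z_\omega-b)^2$. Suppose that some $U_\omega$ exceeds $1/16$. Then $\Ex_\omega Z_\omega\ge(3/16)^2/16>2\cdot10^{-3}$. So the left side is at most $-10^{-3}+\theta'\le-1/\theta$, while the right side is always at least $-1/\theta$.

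Otherwise $Z_\omega=U_\omega$ for all $\omega$. For $x\le1$ and $\theta\ge2$ we have $e^{-\theta x}\ge1-\theta x+\theta x^2/2$. So the right side is at least
\[
-(\bar U-b)+\tfrac12\Ex_\omega(V_\omega-b)^2\ \ge\ -(\bar U-b)+\tfrac{\xi^2}2\,\Ex_\omega(U_\omega-b)^2.
\]
As $\theta'=\xi^2/2$, this proves \eqref{eq:point}, and with it Lemma~\ref{lem:stretch}.\qed

\subsection{Shrinking a game}
Stretching increases the width, and we now reduce it again. The alternation is modeled on Dinur's proof of the PCP theorem \cite{Din}, and the tables below are a form of decodable PCP \cite{DH}. Ordinary composition loses a constant factor in the gap, which we cannot afford. We avoid this loss by storing each proof in the variables of the next copy of the game.

\begin{lemma}\label{lem:shrink}
There is an absolute constant $\beta_0\in(0,10^{-3}]$ with the following property. From a game $\Gamma$ of width $2^{O(p)}$, one can construct a game $\Gamma'$ of width $p^{O(1)}$ that is $2^{O(p)}$-built from $\Gamma$. If $\Gamma$ is satisfiable then so is $\Gamma'$, and $\gap\Gamma'\ge\min(\gap\Gamma,\beta_0)-O(\delta)$.
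\end{lemma}
\begin{proof}
Let $\beta=\min(\gap\Gamma,\beta_0)$, with $\beta_0$ fixed below.

\emph{Short labels.} Encode labels by a Reed--Solomon code over a field of size $2^{O(p)}$, in which distinct codewords agree on at most a $\delta^2$ fraction of the positions. Replace each variable by one clone per position, splitting its weight equally. Accept exactly the encodings of accepted labelings.

To bound the loss we decode at random, in the spirit of Forney \cite{For}. Given a new labeling, let $a_v(x)$ be the fraction of clones of $v$ that match the encoding of $x$. Any $L$ codewords have total agreement at most $1+L^2\delta^2/2$. So fewer than $1/\delta$ of them have $a_v(x)>2\delta$, and $\sum_x\max(a_v(x)-2\delta,0)\le1$.

We can therefore label each $v$ at random, using $x$ with probability at least $a_v(x)-2\delta$. At each leaf, the expected distance of this labeling of $\Gamma$ is at most the new distance plus $2\delta$. Thus the gap drops by at most $2\delta$.

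\emph{Concentration.} Play $\delta^{-3}$ copies of this game. Output all their outputs with equal weight, and require all their circuits to accept. Call the result $\Gamma_1$. It has width $2^{O(p)}$ and labels of $O(p)$ bits. By Azuma's inequality, every labeling has distance at least $\beta-3\delta$, except with probability $\delta^3$.

\emph{Tables.} Fix a leaf of $\Gamma_1$, and let $R=\delta^{-5}$. Map a prime field of size $2^{O(p)}$, larger than $R$, to the output, so that a uniform element approximates the output distribution within total variation $\delta$. A \emph{seed} $\sigma$ is a pair $(\sigma',\sigma'')$ of field elements. It selects the images of $\sigma'+i\sigma''$ for $i=1,\dots,R$. These samples are pairwise independent. Write $x|_\sigma$ for the list of their labels under $x$.

Let $E_1,E_2$ be explicit binary linear codes of constant relative distance, repeated to have the same length $2^{O(p)}$. For each seed, consider the circuit that accepts the pairs $(E_1(x,\zeta),E_2(x|_\sigma))$ in which $x$ is accepted with certificate $\zeta$. The \emph{table} of an accepted $x$ consists of $E_1(x,\zeta)$ and a proof of proximity for each seed. We pad the tables of all leaves to a common length $2^{O(p)}$.

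A \emph{$\sigma$-test} is given a list $y$ of $R$ labels explicitly, and it reads a table. It runs a random proximity test for $\sigma$, computing any needed bits of $E_2(y)$ itself. By adding dummy queries, we make it read exactly $q_0$ bits of the table.

For an arbitrary string $\Pi$, let $x_\Pi$ be the accepted labeling whose $E_1$-encoding, with some certificate, is nearest to the first part of $\Pi$. If $y\ne x_\Pi|_\sigma$, then this first part together with $E_2(y)$ is at constant relative distance from all accepted pairs. Hence a $\sigma$-test rejects $(\Pi,y)$ with probability at least an absolute constant $c_0>0$. Set $\beta_0=\min(10^{-3},c_0/(8q_0))$.

\emph{The game $\Gamma'$.} Play $B=1/\delta$ copies of $\Gamma_1$. Each variable $v$ has a clone $(v,\alpha)$ for every table position $\alpha$. The clone's label is an own label and one \emph{table bit}.

Then, for each copy $j$, draw a seed $\sigma_j$, which selects variables $v_{j,1},\dots,v_{j,R}$. For $j<B$, also draw $R'$ independent $\sigma_j$-tests, where $R'=p^{O(1)}$ is chosen below. Let $\alpha_{j,l}$, for $l\le q_0R'$, be the positions they read, and put $\alpha_{0,l}=1$.

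The output is the list of \emph{entries} $(v_{j,i},\alpha_{j-1,l})$ over all $j,i,l$. The entries have equal weight, and repeated clones are counted with multiplicity. The circuit accepts if there are lists $y_1,\dots,y_B$ such that
\begin{itemize}
\item every entry $(v_{j,i},\cdot)$ has own label $y_{j,i}$, and
\item for every $j<B$ and every $i$, the $R'$ tests of copy $j$ accept $y_j$ when they read the table bits of the clones of $v_{j+1,i}$.
\end{itemize}
The width is $p^{O(1)}$, and $\Gamma'$ is $2^{O(p)}$-built from $\Gamma$.

Given accepted labelings of the outputs of the copies, let the clones of each variable in copy $j+1$ spell out the table for copy $j$. The circuit accepts this. The output of copy $j$ is known when copy $j+1$ begins, so satisfiability is preserved.

\emph{The gap.} Fix a labeling. For $j<B$, let $\Pi_{j,i}$ be the string spelled by the clones of $v_{j+1,i}$, and let $x_{j,i}=x_{\Pi_{j,i}}$.

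There are $2^{O(pR)}$ lists $y$. By Hoeffding's inequality and a union bound, for a suitable $R'=p^{O(1)}$ the following holds with probability at least $1-\delta$:
\begin{enumerate}
\item[(a)] For all $j<B$, all $i$ and all $y\ne x_{j,i}|_{\sigma_j}$, at least $c_0R'/2$ of the tests reject $(\Pi_{j,i},y)$.
\end{enumerate}

Call $(j,i,l)$ \emph{bad} if the own labels of the entries $(v_{j,i'},\alpha_{j-1,l})$, for $i'\le R$, differ from $x_{j,i}|_{\sigma_j}$ in less than a $\beta-5\delta$ fraction of the places. Given the earlier plays, $\alpha_{j-1,l}$ is independent of the play of copy $j$. So, except with probability $\delta^3$, the own labels of the clones $(\cdot,\alpha_{j-1,l})$ have distance at least $\beta-3\delta$, and in particular are that far from $x_{j,i}$.

The seed $\sigma_j$ is independent of these labels and of $x_{j,i}$. By Chebyshev's inequality, a triple is thus bad with probability at most $2\delta^3$. By Markov's inequality, the following holds with probability at least $1-4\delta$:
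\begin{enumerate}
\item[(b)] For every $j<B$, less than a $\delta/2$ fraction of the pairs $(i,l)$ make $(j,i,l)$ bad.
\end{enumerate}

Assume (a) and (b). Change the labeling to an accepted one, with lists $y_j$, and let $d_j$ be the fraction of entries of copy $j$ that change. Fix $j<B$.

If $y_j\ne x_{j,i}|_{\sigma_j}$ for more than half of the $i$, then (a) gives $d_{j+1}\ge c_0/(4q_0)\ge2\beta$. Otherwise, by (b), some $i$ has $y_j=x_{j,i}|_{\sigma_j}$ and is bad for less than a $\delta$ fraction of the $l$. Then $d_j\ge\beta-6\delta$.

Charge $\beta-6\delta$ to $d_{j+1}$ in the first case and to $d_j$ in the second. A term that is charged twice is at least $2\beta$. So $\sum_jd_j\ge(B-1)(\beta-6\delta)$, and the distance is at least $\beta-O(\delta)$.
\end{proof}

\subsection{The result}
\begin{theorem}\label{thm:hard}
Assume ETH. There are absolute constants $\eps_0,c>0$ such that, for every sufficiently large $k$, some class with expansion of order $k$ has the following property. On this class, none of weighted independent set, weighted vertex cover and weighted dominating set can be approximated within $1\pm\eps_0$ in time $\exp(O(\log^{ck}n))$. In particular, none of them has a PTAS.
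\end{theorem}
\begin{proof}
Apply the PCP theorem to a formula with $N$ variables, obtaining $M=N^{O(1)}$ clauses. Form a game whose root holds all the variables, and which outputs a random clause with uniform weights. It has constant width, and $\scol_r\le3M$ for all $r$. If the formula is satisfiable, so is the game. Otherwise its gap is at least an absolute constant $\beta$, which we take to be at most $\beta_0$.

Call this game $\Gamma_P$, with $P$ chosen below. For $p=P,P-1,\dots,p_0+1$, obtain $\Gamma_{p-1}$ from $\Gamma_p$ by stretching and then shrinking. Choose the constant $p_0$ so that every $\Gamma_p$ has width at most $2^p$, and the losses $O(p^{-2})$ sum to at most $\beta/2$. The final game $\Gamma_*=\Gamma_{p_0}$ has constant width. It is satisfiable or has gap at least $\beta/2$, according to whether the formula is satisfiable.

Let $L_p=\prod_{p_0<i\le p}2^i$, so that $L_p=O(L_{p-1}^2)$. By Lemma~\ref{lem:built}, there is an absolute constant $c_1$ such that, for all $p$,
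\[
\scol_r(\Gamma_*)\le L_p^{c_1}\scol_{\lfloor r/L_p\rfloor}(\Gamma_p),\qquad \log|\Gamma_*|\le L_P^{c_1}\log|\Gamma_P|.
\]
Assume $k\ge2c_1$, and let $P$ be minimal with $L_P\ge M^{2/k}$. For $1\le r<L_P$, use the least $p$ with $L_p>r$ to get $\scol_r(\Gamma_*)=O(r^{2c_1})$. For $r\ge L_P$, we get $\scol_r(\Gamma_*)\le3ML_P^{c_1}\le3r^{c_1+k/2}$. So $\scol_r(\Gamma_*)=O(r^k)$ for all $r\ge1$. Furthermore, $\log|\Gamma_*|\le N^{O(1/k)}$, and the construction takes time $\exp(N^{O(1/k)})$.

We now form a graph $F$ in the style of \cite{FGLSS}. For each variable $v$ it has a clique of vertices $(v,x)$, one per label, each of weight $\pi_v=\Pr[v\text{ is output}]$. For each leaf $\lambda$ it has a clique of vertices $(\lambda,y)$, one per accepted labeling, each of weight $\Pr[\lambda]$. Join $(\lambda,y)$ to $(v,x)$ if $v\in O_\lambda$ and $y(v)\ne x$. The total weight is bounded by an absolute constant.

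If an independent set has no vertex $(v,\cdot)$, adding one and removing its neighbors does not decrease the weight. Hence the optimum is $\sum_v\pi_v$ plus the largest probability with which a labeling is accepted. This is $\sum_v\pi_v+1$ in the satisfiable case, and at least $\beta/2$ less otherwise. Thus independent set and, by complementation, vertex cover have a constant multiplicative gap.

For dominating set, add for each edge a new vertex adjacent to its two ends, as heavy as the heavier end. Since $F$ has no isolated vertices, the optimum equals that of vertex cover in $F$.

Order the vertices $(v,x)$ according to $v$, followed by the leaf cliques and then the edge vertices. A path between vertices $(v,x)$ projects to a walk in the graph of $\Gamma_*$ that is no longer. Every other vertex has $|S_r|=O(1)$. So $\scol_r=O(r^k)$ still holds, and by Lemma~\ref{lem:scol} these graphs form a class with expansion of order $k$.

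Finally, $\log n\le N^{O(1/k)}$. For a small absolute $c$, an algorithm as in the statement would therefore solve 3SAT in time $2^{O(\sqrt N)}$.
\end{proof}

\subsection{Separators do not imply fragility}
A simpler game, without labels, gives an unconditional result.

\begin{theorem}\label{thm:fragile}
For every $\eps>0$ there is a class with $\nabla_r=O(\log^9(r+2))$ that has the following property. For every $t$, it contains a vertex-weighted graph $G$ of total weight $1$ in which every set $X$ with $\tw(G-X)\le t$ has weight at least $1-\eps$. For $\eps<1$, this class is not fractionally treewidth-fragile.
\end{theorem}
\begin{proof}
Let $s_i=(i+i_0)^4$, where $i_0$ is so large that $\sum_{i\ge0}2s_i^{-1/3}\le\eps/2$. Given $t$, choose $L$ with $(t+2)/s_L\le\eps/2$.

The game $\FF_L$ has $s_L$ variables at its root and $s_L^5$ equally likely leaves, each of which outputs all the variables. For $i<L$, the game $\FF_i$ plays $s_i$ copies of $\FF_{i+1}$. It then outputs one variable from the output of each copy, chosen uniformly and independently. Let $G$ be the graph of $\FF_0$, with weights $w(v)=\Pr[v\text{ is output}]/s_0$.

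\emph{Expansion.} A link of an $\FF_i$-block between distinct variables has length at least $2^i$. This is clear for $i=0$. Two variables of one $\FF_{i+1}$-block are never selected together. By Observation~\ref{obs:local}(a), a link between them passes through a later copy in the enclosing $\FF_i$-block. So it consists of at least two links of that block.

Let $y\in S_r(x)$ with $y\ne x$, and let the innermost block containing both be a block of $\FF_i$. The witnessing path splits into links of this block, so $2^i\le r$. For $i<L$, the variable $y$ is in the output of an earlier copy in this block. For $i=L$, it is one of $s_L$ variables. Hence $\scol_r(G)\le1+\sum_{i\le\log_2r}s_is_{i+1}$, and Lemma~\ref{lem:scol} gives the bound on $\nabla_r$.

\emph{Treewidth.} Suppose that $\tw(G-X)\le t$. Consider a leaf $\lambda$ of an $\FF_i$-block. Two of its output variables are \emph{joined at $\lambda$} if they are the ends of a link in $G-X$ whose edges come from final outputs in the subtree of $\lambda$. Let $m(\lambda)$ be the largest size of a pairwise joined set of output variables outside $X$, divided by $s_i$.

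In a block of $\FF_L$, call a pair \emph{thick} if it is joined at $s_L^2$ or more leaves. Links below different leaves are internally disjoint. So the graph of thick pairs is a minor of $G-X$, and it has no clique larger than $t+1$. At most $s_L^4$ leaves join a pair that is not thick. Thus $\Ex\,m\le(t+2)/s_L\le\eps/2$.

Now take a block of $\FF_i$ with $i<L$, and write $s=s_i$. Condition on the plays of its copies, which end at leaves $\lambda_1,\dots,\lambda_s$. Let $v\notin X$ be a variable of a copy later than $j$. Let $N_j(v)$ be the set of variables in the output at $\lambda_j$ that reach $v$ by a path in $G-X$ whose interior and edges come from below $\lambda_j$. These variables are pairwise joined at $\lambda_j$, through $v$. So they form at most an $m(\lambda_j)$ fraction of that output.

Let $x_1,\dots,x_s$ be the selected variables. If a pairwise joined set has last element $x_l$, then each of its other elements $x_j$ lies in $N_j(x_l)$. Given $x_l$, these events are independent. Hoeffding's lemma, applied to the maximum over $l$, gives
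\[
\Ex\,m\le\frac1s\sum_jm(\lambda_j)+\frac1s+\sqrt{\frac{\ln s}{2s}}\le\frac1s\sum_jm(\lambda_j)+2s^{-1/3}.
\]
By induction, $\Ex\,m\le\eps$ for $\FF_0$. The outputs of $\FF_0$ are cliques of $G$, so there $\Ex\,m=1-w(X)$. This proves that $w(X)\ge1-\eps$.

Finally, a random set that contains each vertex with probability less than $1-\eps$ has expected weight less than $1-\eps$. So the class is not fragile.
\end{proof}

The subgraph closure of this class has polynomial expansion, and hence strongly sublinear separators. It is a counterexample to the conjecture of \cite{Dv16}.

\section{Conclusions}\label{sec:concl}
Under ETH, for large $k$ and small fixed $\eps$, the weighted versions of independent set, vertex cover and dominating set have approximation complexity $\exp(\log^{\Theta(k)}n)$ on graphs with expansion of order $k$. Their unweighted versions have PTAS's on the same graphs, and low-density inputs keep a PTAS even with weights.

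We did not determine the smallest $k$ for which a PTAS fails to exist. Our algorithm does not handle the demand and connectivity constraints that \cite{HQ} allows in the unweighted case. We also do not know whether $\eta=2^{-O(1/\eps)}$ in Theorem~\ref{thm:alg} can be replaced by a power of $\eps$.

\begin{thebibliography}{99}\small
\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 45, 1998.
\bibitem{BCS} E. Ben-Sasson, A. Chiesa, and N. Spooner. Interactive oracle proofs. \emph{TCC}, 2016.
\bibitem{BGHSV} E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, and S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. \emph{SIAM J. Comput.}, 36, 2006.
\bibitem{BC} \'E. Bonnet and Y. Chang. QPTAS for Max Weight Independent Set in graphs with strongly edge-sublinear separators. arXiv:2610.16025, 2026.
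\bibitem{Chan} T. M. Chan. Polynomial-time approximation schemes for packing and piercing fat objects. \emph{J. Algorithms}, 46, 2003.
\bibitem{Din} I. Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 54, 2007.
\bibitem{DH} I. Dinur and P. Harsha. Composition of low-error 2-query PCPs using decodable PCPs. \emph{SIAM J. Comput.}, 42, 2013.
\bibitem{DR} I. Dinur and O. Reingold. Assignment testers: towards a combinatorial proof of the PCP theorem. \emph{SIAM J. Comput.}, 36, 2006.
\bibitem{Dv13} Z. Dvo\v{r}\'ak. Constant-factor approximation of the domination number in sparse graphs. \emph{European J. Combin.}, 34, 2013.
\bibitem{Dv16} Z. Dvo\v{r}\'ak. Sublinear separators, fragility and subexponential expansion. \emph{European J. Combin.}, 52, 2016.
\bibitem{Dv18} Z. Dvo\v{r}\'ak. On classes of graphs with strongly sublinear separators. \emph{European J. Combin.}, 71, 2018.
\bibitem{Dv20} Z. Dvo\v{r}\'ak. Baker game and polynomial-time approximation schemes. \emph{SODA}, 2020.
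\bibitem{Dv22} Z. Dvo\v{r}\'ak. Approximation metatheorems for classes with bounded expansion. \emph{SWAT}, 2022.
\bibitem{DL} Z. Dvo\v{r}\'ak and A. Lahiri. Approximation schemes for bounded distance problems on fractionally treewidth-fragile graphs. \emph{ESA}, 2021.
\bibitem{DLP} Z. Dvo\v{r}\'ak, D. Lokshtanov, F. Panolan, S. Saurabh, J. Xue, and M. Zehavi. Efficient approximation for subgraph-hitting problems in sparse graphs and geometric intersection graphs. arXiv:2304.13695, 2023.
\bibitem{DN} Z. Dvo\v{r}\'ak and S. Norin. Strongly sublinear separators and polynomial expansion. \emph{SIAM J. Discrete Math.}, 30, 2016.
\bibitem{FGLSS} U. Feige, S. Goldwasser, L. Lov\'asz, S. Safra, and M. Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 43, 1996.
\bibitem{For} G. D. Forney. Generalized minimum distance decoding. \emph{IEEE Trans. Inform. Theory}, 12, 1966.
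\bibitem{HQ} S. Har-Peled and K. Quanrud. Approximation algorithms for polynomial-expansion and low-density graphs. \emph{SIAM J. Comput.}, 46, 2017. arXiv:1501.00721.
\bibitem{IP} R. Impagliazzo and R. Paturi. On the complexity of $k$-SAT. \emph{J. Comput. Syst. Sci.}, 62, 2001.
\bibitem{MWZ} B. F. Mezei, M. Wrochna, and S. \v{Z}ivn\'y. PTAS for sparse general-valued CSPs. \emph{LICS}, 2021.
\bibitem{Mun} A. Munaro. Clique-dependent strongly sublinear treewidth and strongly sublinear tree-independence number. arXiv:2609.24684, 2026.
\bibitem{PRS} S. Plotkin, S. Rao, and W. D. Smith. Shallow excluded minors and improved graph decompositions. \emph{SODA}, 1994.
\end{thebibliography}
\end{document}
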